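\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,mathtools}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Di}{\mathbb{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\uL}{\underline{L}}
\newcommand{\uF}{\underline{F}}
\newcommand{\ang}[1]{\left\langle{#1}\right\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}

\title[Logarithmic concentration of wave maps]{Logarithmic concentration of large energy solutions of the wave map problem}
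\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider wave maps from $\R^{1+2}$ into an arbitrary closed manifold, with no symmetry assumption and no restriction on the energy $E$. We prove an a priori decay estimate in light cones, which improves on the energy bound by a power of the logarithm of the ratio of the initial and final times.

We deduce a quantitative form of the bubbling theorem of Sterbenz and Tataru. Let $t$ be the time remaining before a singularity. For a set of $t$ of logarithmic density one, the energy in the interior of the light cone is carried by a nonempty collection of $O(E)$ balls of radius $t|\log t|^{-c/E}$, where $c>0$ depends only on the target. The same holds as $t\to\infty$ for global solutions that fail to scatter. In particular, along these times every subcritical norm of a singular solution exceeds the self-similar rate by a power of $|\log t|$. The blow-up solutions of Rapha\"el and Rodnianski show that the order $1/E$ of the exponent is optimal.
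\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed Riemannian manifold, isometrically embedded in $\R^n$. A map $\phi$ from an open subset of $\R^{1+2}$ into $M$ is a wave map if
\begin{equation}\label{wm}
\Box\phi\perp T_\phi M,\qquad \Box=-\p_t^2+\Delta .
\end{equation}
We write $|\p\phi|^2=|\p_t\phi|^2+|\nabla\phi|^2$ and
\[
\E(t;A):=\int_A|\p\phi(t,x)|^2\,dx .
\]
The total energy is conserved, and it is invariant under the scaling $\phi(t,x)\mapsto\phi(\lambda t,\lambda x)$.

\subsection{Bubbling and the self-similar scale}

The large data theory of \eqref{wm} rests on the fact that energy cannot concentrate at the self-similar scale. Under symmetry assumptions this goes back to Christodoulou, Tahvildar-Zadeh \cite{CTZ} and Shatah, Tahvildar-Zadeh \cite{STZ}. Struwe \cite{St} showed that an equivariant solution which breaks down at time $T_+$ develops a harmonic sphere at scales $\lambda_n=o(T_+-t_n)$. C\^ote, Kenig, Lawrie, and Schlag \cite{CKLS} proved that a corotational blow-up solution of degree one, with energy below three times that of the ground state $Q$, is the sum of $Q(\cdot/\lambda(t))$, a fixed map, and a vanishing error, where
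\begin{equation}\label{little o}
\lambda(t)=o(T_+-t).
\end{equation}
Their work was one of the starting points for the soliton resolution theorems for equivariant maps \cite{Co,JK,DKMM,JL}.

Without symmetry, the small data theory is due to Tao \cite{T1}, Krieger \cite{Kr}, and Tataru \cite{Tat}. Large data were treated by Sterbenz, Tataru \cite{ST1,ST2}, Tao \cite{T2}, and Krieger, Schlag \cite{KS}. For a general closed target, \cite{ST2} shows that a singularity produces a harmonic sphere along a sequence of times, at a scale satisfying \eqref{little o}. Finer descriptions were obtained for spherical targets by Grinis \cite{Gri}, and near the ground state by Duyckaerts, Jia, Kenig, and Merle \cite{DJKM}.

None of these theorems gives a rate in \eqref{little o}, a limitation that is pointed out in \cite{CKLS}. Rates are known for particular families of solutions, see \cite{RS,KST,RR,JLR,Kim} and the recent multi-bubble constructions \cite{KP,HK}. Among the slowest are the $k$-equivariant solutions of Rapha\"el and Rodnianski \cite{RR}, for which
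\begin{equation}\label{RR}
\lambda(t)=(c_k+o(1))\,(T_+-t)\,|\log(T_+-t)|^{-\frac1{2k-2}},\qquad k\ge2 .
\end{equation}
The purpose of this paper is to show that a logarithmic gain of this kind is a property of all wave maps, whatever the target and the energy. To our knowledge, no rate was previously available in this generality.

\subsection{An a priori estimate in light cones}

For an interval $I\subset(0,\infty)$ set
\[
\Sigma_t:=\{|x|\le t\},\qquad K(I):=\{(t,x) : t\in I,\ |x|\le t\}.
\]
By a \emph{wave map in $K(I)$ of energy at most $E$} we mean a smooth solution of \eqref{wm} near $K(I)$ with $\E(t;\Sigma_t)\le E$ for all $t\in I$. We always take $E\ge1$. The scale invariant quantity
\[
A(t):=\frac1t\int_{\Sigma_t}|\p\phi(t,x)|\,dx
\]
is at most $(\pi E)^{1/2}$. It measures how much of the solution lives at scale $t$: a bubble of size $\lambda$ contributes at least a multiple of $\lambda/t$.

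\begin{thm}[A priori decay]\label{decay}
There exists $c=c(M)>0$, and for each $E\ge1$ a constant $C=C(E,M)$, with the following property. If $\phi$ is a wave map in $K([t_0,t_1])$ of energy at most $E$, and $\Lambda:=\log(t_1/t_0)\ge1$, then
\begin{equation}\label{main est}
\frac1\Lambda\int_{t_0}^{t_1}A(t)\,\frac{dt}{t}\le C\Lambda^{-c/E}.
\end{equation}
\end{thm}

\begin{rem}
The order $1/E$ of the exponent cannot be improved when $M=\Sp^2$. Indeed, by \cite[Theorem 1.1]{RR}, the solutions in \eqref{RR} converge in $H^1_{\mathrm{loc}}$, after rescaling by $\lambda(t)$, to a harmonic map of degree $k$, and their energy in the backward cone tends to $8\pi k$. After time reversal they satisfy $A(t)\gtrsim|\log t|^{-1/(2k-2)}$. Taking $t_0=e^{-2\Lambda}$ and $t_1=e^{-\Lambda}$, we see that for $E=8\pi k+1$ the exponent in \eqref{main est} is at most $1/(2k-2)$.
\end{rem}

\begin{rem}
Since $C$ depends only on the energy and the target, \eqref{main est} passes to limits of smooth solutions in $C(\dot H^1\times L^2)$. Thus it is an estimate in the energy class.
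\end{rem}

\subsection{Concentration below the self-similar scale}

We next consider the two kinds of infinite cones. The case $I=(0,1]$ describes, after time reversal and translation, the approach to a possible singularity. The case $I=[1,\infty)$ describes a global solution. We write $t\to\ast$ for $t\to0$ in the first case and for $t\to\infty$ in the second. We say that $\phi$ has \emph{time-like concentration} if
\begin{equation}\label{tl}
\limsup_{t\to\ast}\ \E(t;\{|x|\le\gamma_0t\})>0\quad\text{for some }\gamma_0<1 .
\end{equation}
By \cite[Theorems 1.2, 1.3, 1.5]{ST2}, \eqref{tl} holds whenever the origin is a singular point. It also holds whenever $\phi$ is a global finite energy solution that does not scatter, the cone being placed so that the energy outside it is small.

\begin{thm}[Quantitative bubbling]\label{bubble}
There exist $c,C_0>0$ depending only on $M$, and $C,a>0$, $\gamma<1$ depending only on $E$ and $M$, such that the following holds. Let $I=(0,1]$ or $I=[1,\infty)$, let $\phi$ be a wave map in $K(I)$ of energy at most $E$, and set
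\[
\e(t):=|\log t|^{-c/E}.
\]
Then there is a set $\G\subset I$ with
\begin{equation}\label{density}
\int_{\{t\in I\setminus\G\,:\,|\log t|\le\Lambda\}}\frac{dt}{t}\le C\Lambda^{4/5}\qquad\text{for all }\Lambda\ge1,
\end{equation}
and for each $t\in\G$ there are points $x_1,\dots,x_J$, with $0\le J=J(t)\le C_0E$ and $|x_j|\le\gamma t$, such that, with $\e=\e(t)$,
\begin{gather}
\E\big(t;B(x_j,\e t)\big)\ge a\qquad\text{for }1\le j\le J,\label{in}\\
\E\Big(t;\{|x|\le(1-\e)t\}\setminus\bigcup_{j\le J}B(x_j,\e t)\Big)\le\e .\label{out}
\end{gather}
If $\phi$ has time-like concentration, then $J(t)\ge1$ for all $t\in\G$ sufficiently close to $\ast$.
\end{thm}

The theorem bounds the size of the largest bubble, and it bounds subcritical norms from below.

\begin{cor}[Universal rates]\label{rates}
Let $\phi$, $\G$, and $\e(t)$ be as in Theorem~\ref{bubble}.
\begin{itemize}
\item[($a$)] Let $t_n\in\G$, $t_n\to\ast$, $\limsup|x_n|/t_n<1$, and $\lambda_n/t_n\to0$. If $\phi(t_n,x_n+\lambda_n\,\cdot)$ converges weakly in $H^1_{\mathrm{loc}}(\R^2)$ to a nonconstant map, then $\lambda_n=O\big(t_n|\log t_n|^{-c/E}\big)$.
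\item[($b$)] If $\phi$ has time-like concentration and $2<p\le\infty$, then for $t\in\G$ sufficiently close to $\ast$,
\[
\|\p\phi(t)\|_{L^p(\Sigma_t)}\gtrsim\big(t^{-1}|\log t|^{c/E}\big)^{1-\frac2p}.
\]
\end{itemize}
\end{cor}

For instance, any smooth wave map of energy at most $E$ which blows up at time $T_+$ satisfies
\[
\|\p\phi(t)\|_{L^\infty}\gtrsim\frac{|\log(T_+-t)|^{c/E}}{T_+-t}
\]
on a set of times of logarithmic density one at $T_+$. In the setting of \cite[Theorem 1.3]{CKLS}, part ($a$) improves \eqref{little o} to $\lambda(t)\lesssim(T_+-t)|\log(T_+-t)|^{-c'}$ on such a set, with a numerical constant $c'>0$.

For localized data we obtain an integrable bound and a conclusion valid at all times.

\begin{thm}[Localized data]\label{loc}
Let $\phi$ be a smooth wave map on $[0,\infty)\times\R^2$ of energy at most $E$, and suppose that $\p\phi(0)$ is compactly supported. Then $t^{-1}\|\p\phi(t)\|_{L^1(\R^2)}\to0$ as $t\to\infty$, and for $p=C_0E$, with $C_0=C_0(M)$,
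\[
\int_1^\infty\Big(\frac{\|\p\phi(t)\|_{L^1(\R^2)}}{t}\Big)^p\,\frac{dt}{t}<\infty .
\]
\end{thm}

\begin{rem}
These results fall short of soliton resolution without symmetry. We do not decompose the energy inside the balls $B(x_j,\e t)$, and we make no assertion about the layer $(1-\e)t\le|x|\le t$. We also do not determine the best value of $c$.
\end{rem}

\subsection{Remarks on the proofs of the main results}

The broad plan is that of \cite{ST2}. A weighted energy estimate shows that $\phi$ is often almost self-similar. A self-similar wave map of finite energy is a harmonic map from the disc with constant boundary values, and is therefore constant by theorems of Qing \cite{Q} and Lemaire \cite{Lem}. The passage from the first fact to the second is by compactness, and this is where the rate is lost.

We replace that passage by an estimate with polynomial losses, Proposition~\ref{local}. The difficulty is that the solution contains bubbles at scales over which we have no control, together with waves of arbitrarily high frequency. We cut out boundedly many small discs, and approximate $\phi$ on what remains by a smooth, almost harmonic map $V$. A Pohozaev identity, which is applied to $\phi$ itself and thus takes the discs into account, shows that $\nabla V$ is small on a circle near the boundary. We then propagate this smallness inward with the maximum principle for $\log(\delta^2+|\p_zV|^2)$. Both the curvature of the target and the excised discs enter only through a measure of mass $O(E)$. This is the origin of the exponent $c/E$.

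\subsubsection{Results and ideas used in the proofs}
\begin{itemize}
\item The small data theorem of Tao and Tataru, stated as Theorem~\ref{small} below. Its use to obtain local regularity for almost stationary maps comes from \cite{ST2}. The large data results of \cite{ST1,ST2} serve only to verify \eqref{tl}.
\item The Morawetz-type multiplier of Grillakis \cite{G}, Tao \cite{T2}, and Sterbenz, Tataru \cite{ST2}. We let its vertex move with time.
\item The realization of $M$ as a totally geodesic submanifold, see H\'elein \cite{Hel}, and the small energy elliptic estimate of Sacks and Uhlenbeck \cite{SU}.
\item The Bochner formula for $\log|\p_zV|^2$, see Schoen and Yau \cite{SY}. Related ideas are used for almost harmonic maps by Topping \cite{Top}. The exponential integrability of potentials is as in Brezis and Merle \cite{BM}.
\end{itemize}

\subsection{Structure of the paper}
Section~\ref{prelim} contains the energy estimates and the input from the small data theory. In Section~\ref{outline} we state Proposition~\ref{local} and deduce the main results from it. The map $V$ is constructed in Section~\ref{approx}. In Section~\ref{rigid} we prove that it is almost constant and finish the proof of Proposition~\ref{local}.

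\subsection{Notation and conventions}
Unless stated otherwise, implicit constants in $\lesssim$ and $O(\cdot)$ depend on $E$ and $M$. The letter $C_0$ denotes constants that depend only on $M$. The \emph{logarithmic measure} on $(0,\infty)$ is $dt/t$. In polar coordinates $(r,\theta)$ we set
\[
u=t-r,\quad L=\p_t+\p_r,\quad \uL=\p_t-\p_r,\quad \nabla_\theta=r^{-1}\p_\theta,\quad S=t\p_t+r\p_r .
\]

\section{Preliminaries}\label{prelim}

\subsection{Energy and flux}
Let $\phi$ be a wave map in $K(I)$ of energy at most $E$. Put
\[
F:=|L\phi|^2+|\nabla_\theta\phi|^2,\qquad \uF:=|\uL\phi|^2+|\nabla_\theta\phi|^2,
\]
so that $F+\uF=2|\p\phi|^2$. The energy identity in the region $\{t-r\ge u\}$ shows that the flux $\iint F\,r\,d\theta\,dt$ through $\{t-r=u\}\cap K(I)$ is at most $E$, for each $u\ge0$. Hence, for any function $f\ge0$,
\begin{equation}\label{flux}
\iint_{K(I)}f(u)F\,dx\,dt\le E\int_0^\infty f(u)\,du .
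\end{equation}
We denote by $\F(I)\le E$ the flux through the lateral boundary $\{u=0\}$ of $K(I)$. The deviation from self-similarity is measured by the scale invariant quantity
\begin{equation}\label{D}
\D(I):=\F(I)+\iint_{K(I)}|S\phi|^2\,\frac{dx\,dt}{t^3}.
\end{equation}

\subsection{A weighted energy estimate}
The tensor $T_{\alpha\beta}=\ang{\p_\alpha\phi,\p_\beta\phi}-\frac12m_{\alpha\beta}\ang{\p^\gamma\phi,\p_\gamma\phi}$, where $m$ is the Minkowski metric, is divergence free. For $0\le\kappa\le1$ define
\[
\rho_\kappa^2:=(1+\kappa)^2t^2-r^2,\qquad \omega_\kappa^2:=\frac{(1+\kappa)t+r}{(1+\kappa)t-r},
\]
\[
X_\kappa:=\frac{S+\kappa t\p_t}{\rho_\kappa}=\frac12\big(\omega_\kappa L+\omega_\kappa^{-1}\uL\big),
\]
and
\begin{equation}\label{H}
H_\kappa(t):=\int_{\Sigma_t}T(\p_t,X_\kappa)\,dx=\frac14\int_{\Sigma_t}\big(\omega_\kappa F+\omega_\kappa^{-1}\uF\big)\,dx .
\end{equation}
Note that $1\le\omega_\kappa\le\omega_0$.

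\begin{lem}\label{mono}
There is a numerical constant $C_1$ such that, for $0<\kappa\le1$ and $[t_0,t_1]\subset I$,
\begin{multline}\label{mono est}
H_\kappa(t_1)+\iint_{K([t_0,t_1])}\frac{|S\phi+\kappa t\p_t\phi|^2}{\rho_\kappa^3}\,dx\,dt\\
\le H_\kappa(t_0)+C_1\kappa^{-\frac12}\F([t_0,t_1])+C_1\kappa^{\frac12}E\Big(1+\log\frac{t_1}{t_0}\Big).
\end{multline}
In particular, if $\Lambda=\log(t_1/t_0)\ge1$, then
\begin{equation}\label{sqrt}
\D([t_0,t_1])\lesssim\Lambda^{1/2}.
\end{equation}
\end{lem}

\begin{proof}
Let $X^{(q)}$ be the unit time-like radial field centered at $(-q,0)$, and let $\rho$ be the Lorentzian distance to that point. For constant $q$ we have $\p_\alpha X^{(q)}_\beta=\rho^{-1}(m_{\alpha\beta}+X^{(q)}_\alpha X^{(q)}_\beta)$, and so $T^{\alpha\beta}\p_\alpha X^{(q)}_\beta=\rho^{-1}|X^{(q)}\phi|^2$. Since $X_\kappa$ is $X^{(q)}$ evaluated at $q=\kappa t$, the divergence theorem gives
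\[
\frac{d}{dt}H_\kappa+\int_{\Sigma_t}\frac{|X_\kappa\phi|^2}{\rho_\kappa}\,dx=\int_{\p\Sigma_t}T(L,X_\kappa)+\kappa\int_{\Sigma_t}T\big(\p_t,\p_qX^{(q)}\big)\,dx .
\]
On $\p\Sigma_t$ we have $T(L,X_\kappa)\le\omega_\kappa F$ and $\omega_\kappa^2\le3/\kappa$. Moreover $\p_qX^{(q)}$ equals $\frac12(\omega_\kappa L-\omega_\kappa^{-1}\uL)$ times a scalar of size at most $(u+\kappa t)^{-1}$. For $t\in[s,2s]$ the last integrand, including the factor $\kappa$, is therefore bounded by a numerical multiple of
\[
\kappa s^{\frac12}(u+\kappa s)^{-\frac32}F+\kappa^{\frac12}s^{-1}\uF .
\]
By \eqref{flux} and the energy bound, the integral of this expression over $K([s,2s]\cap I)$ is at most a numerical multiple of $\kappa^{1/2}E$. Summing over dyadic $s$ gives \eqref{mono est}.

To obtain \eqref{sqrt}, take $\kappa=1/\Lambda$ and use $H_\kappa(t_0)\lesssim\kappa^{-1/2}$, $\rho_\kappa\le2t$, and $|S\phi|^2\le2|S\phi+\kappa t\p_t\phi|^2+2\kappa^2t^2|\p_t\phi|^2$.
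\end{proof}

\subsection{A consequence of the small data theory}
Let $P_k$ be the Littlewood--Paley projection to $|\xi|\simeq2^k$. Let $Q_j$ be the space-time projection to modulation $||\xi_0|-|\xi||\simeq2^j$, where $\xi_0$ is the time frequency.

\begin{thm}[\cite{T1,Tat}; see {\cite[Theorem 1.1]{ST2}}]\label{small}
Smooth initial data with sufficiently small energy, constant outside a compact set, generate a global smooth wave map into $M$. It satisfies
\begin{equation}\label{Xsb}
\sup_{j,k\in\mathbb Z}\,2^{j/2}\|Q_jP_k\p\phi\|_{L^2(\R^{1+2})}\le C_0 .
\end{equation}
\end{thm}

The bound \eqref{Xsb} is the $X^{0,1/2}_\infty$ component of the dispersive norm of \cite{T1,ST1}, and it is the only component that we use.

\begin{lem}\label{box}
There exists $\e_0=\e_0(M)>0$ such that, if $\phi$ is a smooth wave map near $\{|t|+|x|\le1\}$ with $\E(0;B(0,1))\le\e_0$, then
\[
\Big|\iint\ang{\Box\phi,\xi}\,dx\,dt\Big|\le C_0\|\xi\|_{H^{2/3}(\R^{1+2})}\quad\text{for all }\xi\in C_0^\infty(\{|t|+|x|<\tfrac12\}).
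\]
\end{lem}

\begin{proof}
Choose $r_0\in(\frac34,1)$ with $\int_{|x|=r_0}|\nabla\phi(0)|^2\le4\e_0$. The image of this circle has diameter $O(\e_0^{1/2})$. We interpolate linearly to a constant on $r_0\le|x|\le2$, project to $M$, smooth near the two circles, and cut off the velocity outside $B(0,\frac12)$. The new data have energy at most $C_0\e_0$ and agree with the old ones on $B(0,\frac12)$. By finite speed of propagation we may thus assume that $\phi$ is the solution given by Theorem~\ref{small}.

As $|\Box\phi|\le C_0|\p\phi|^2$ is bounded in $L^\infty_tL^1_x$, Bernstein's inequality bounds $P_{<0}\Box\phi$ in $L^\infty_tL^2_x$. For $k\ge0$, \eqref{Xsb} gives $\|Q_jP_k\Box\phi\|_{L^2}\le C_02^{j/2}$, and this piece has space-time frequency $\simeq2^{\max(j,k)}$. Since
\[
\sum_{k\ge0}\sum_{j\in\mathbb Z}2^{\frac j2}\,2^{-\frac23\max(j,k)}<\infty,
\]
the function $P_{\ge0}\Box\phi$ is bounded in $H^{-2/3}(\R^{1+2})$.
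\end{proof}

\subsection{Hyperbolic coordinates}
It is convenient to have an equation that makes sense for $\R^n$-valued maps. Let $\Pi$ be the nearest point projection onto $M$. Near $M$, average the Euclidean metric with its pull-back under the involution $2\Pi-\mathrm{Id}$, and patch the result to the Euclidean metric away from $M$. We obtain a metric $\tilde g$ on $\R^n$ which induces the original metric on $M$. Being the fixed point set of an isometry, $M$ is totally geodesic for $\tilde g$. The Christoffel symbols $\Gamma$ of $\tilde g$ are smooth and compactly supported, and a wave map satisfies $\Box\phi+\Gamma(\phi)(\p^\alpha\phi,\p_\alpha\phi)=0$. For $V$ mapping a planar domain into $\R^n$, we denote the tension field by
\[
\T(V):=\Delta V+\Gamma(V)(\nabla V,\nabla V).
\]

We parametrize the interior of the cone by $(\tau,z)\in\R\times\Di$, where $\Di\subset\mathbb C$ is the unit disc:
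\[
t=e^\tau\,\frac{1+|z|^2}{1-|z|^2},\qquad x=e^\tau\,\frac{2z}{1-|z|^2}.
\]
With $\Omega=2/(1-|z|^2)$, the Minkowski metric is $e^{2\tau}(-d\tau^2+\Omega^2|dz|^2)$, and $S=\p_\tau$. Writing $d=1-|z|$, $\rho=\rho_0=e^\tau$, and $\omega=\omega_0$, we have
\begin{equation}\label{geom}
\frac1{2d}\le\frac t\rho\le\frac1d,\qquad \frac{d^2}2\le\frac ut\le d^2,\qquad \frac1d\le\omega\le\frac2d .
\end{equation}
In these coordinates $\nabla$ and $\Delta$ refer to the variable $z$. The equation becomes
\begin{equation}\label{hyp}
\Delta\phi-\Omega^2(\phi_{\tau\tau}+\phi_\tau)=\NN,
\end{equation}
where
\[
\NN:=\Omega^2\rho^2\,\Box\phi=-\Gamma(\phi)(\nabla\phi,\nabla\phi)+\Omega^2\Gamma(\phi)(\phi_\tau,\phi_\tau)\perp T_\phi M .
\]
The density $e:=\frac12(\Omega^2|\phi_\tau|^2+|\nabla\phi|^2)$ obeys
\begin{equation}\label{cons}
\p_\tau e=\dv\ang{\phi_\tau,\nabla\phi}-\Omega^2|\phi_\tau|^2 .
\end{equation}
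In terms of the unit space-like field $Y=\frac12(\omega L-\omega^{-1}\uL)=X_0-\omega^{-1}\uL$,
\begin{equation}\label{e lab}
2e\,d\tau\,dz=\big(|X_0\phi|^2+|Y\phi|^2+|\nabla_\theta\phi|^2\big)\frac{dx\,dt}{\rho}.
\end{equation}
The expression in parentheses lies between $\omega^{-2}|\p\phi|^2$ and $\omega^2|\p\phi|^2$. Dilations act by translation in $\tau$, and Lorentz transformations act by isometries of $\Omega^2|dz|^2$. Both preserve $e\,dz$.

\section{Outline of the proofs of the main results}\label{outline}

The heart of the paper is the following statement, which is proved in Sections~\ref{approx} and~\ref{rigid}.

\begin{prop}[Structure of almost self-similar wave maps]\label{local}
There exist $c_1\in(0,1)$ and $C_0$ depending only on $M$, and $\eta_0,a>0$, $\gamma<1$ depending only on $E$ and $M$, such that the following holds. Let $0<\eta\le\eta_0$, and let $\phi$ be a wave map in $K([\eta,\eta^{-1}])$ of energy at most $E$ with
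\[
\D([\eta,\eta^{-1}])\le\eta .
\]
Set $\e=\eta^{c_1/E}$. Then there are $v_1,\dots,v_J\in\R^2$, with $0\le J\le C_0E$ and $|v_j|\le\gamma$, such that \eqref{in} and \eqref{out} hold with $x_j=tv_j$ for every $t\in[1,2]$.
\end{prop}

We call a time $s$ \emph{$\eta$-good} if $[\eta s,s/\eta]\subset I$ and $\D([\eta s,s/\eta])\le\eta$. By scaling, the proposition applies to $t\in[s,2s]$ for such $s$. Applying the Cauchy--Schwarz inequality separately on the balls, on the outer layer, and on the rest of $\Sigma_s$, we find
\begin{equation}\label{A good}
A(s)\lesssim\eta^{c_1/(2E)}\qquad\text{if $s$ is $\eta$-good and }\eta\le\eta_0 .
\end{equation}
By Fubini's theorem and Chebyshev's inequality, the set of $s\in I$ that are not $\eta$-good has logarithmic measure at most
\begin{equation}\label{bad}
2\log(1/\eta)\big(1+\eta^{-1}\D(I)\big).
\end{equation}
If $I$ has logarithmic length $\Lambda\ge2$ and $\eta=\Lambda^{-1/4}$, then \eqref{sqrt} shows that \eqref{bad} is $O(\Lambda^{4/5})$.

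\begin{proof}[Proof of Theorem~\ref{decay}]
We may assume that $\Lambda$ is large, since $A\lesssim1$. Take $\eta=\Lambda^{-1/4}$. We use \eqref{A good} at good times and $A\lesssim1$ at the others. The left side of \eqref{main est} is then $O(\Lambda^{-c_1/(8E)}+\Lambda^{-1/5})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{bubble}]
\emph{Step 1: The set $\G$.} For each large dyadic $\Lambda$, put into $\G$ the times that are $\Lambda^{-1/4}$-good for the interval $\{t\in I:\Lambda\le|\log t|\le2\Lambda\}$. Then \eqref{density} holds. The statements \eqref{in} and \eqref{out} remain true when $\e$ is increased, so they follow from Proposition~\ref{local} with $c=c_1/8$.

\emph{Step 2: A gap for $H_\kappa$.} Let $s$ be $\eta$-good, with $\eta$ small, and let $J$ and $\e$ be as in Proposition~\ref{local}. By \eqref{H},
\begin{equation}\label{H low}
H_\kappa(t)\ge\tfrac14(1-\gamma')^{1/2}\,\E(t;\{|x|\le\gamma't\})\qquad\text{for all }\gamma'<1,\ \kappa\le1 .
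\end{equation}
Hence there is $m_1=m_1(E,M)>0$ such that
\begin{equation}\label{gap1}
J\ge1\quad\Longrightarrow\quad H_\kappa(s)\ge m_1 .
\end{equation}
On the other hand, there is $C_2=C_2(E,M)$ such that
\begin{equation}\label{gap2}
J=0\quad\Longrightarrow\quad\min_{t\in[s,2s]}H_\kappa(t)\le C_2(\e+\kappa)^{1/2}.
\end{equation}
To see this, take $s=1$ and integrate \eqref{H} over $t\in[1,2]$. The region $u\ge\e t$ contributes $O(\e^{1/2})$, by \eqref{out} and the bound $\omega_\kappa\lesssim\e^{-1/2}$. In the region $u\le\e t$ we have $\omega_\kappa\lesssim u^{-1/2}$ and $\omega_\kappa^{-1}\lesssim(\e+\kappa)^{1/2}$, and we use \eqref{flux}.

\emph{Step 3: Time-like concentration persists.} Assume \eqref{tl}. By \eqref{H low} there are $m\in(0,m_1]$ and $t_n\to\ast$ with $H_\kappa(t_n)\ge m$ for all $\kappa\le1$. We make three choices in turn.
\begin{itemize}
\item Fix $\Lambda$ so large that every subinterval of $I$ of logarithmic length $\Lambda$ contains a $\Lambda^{-1/4}$-good time $s$ together with $[s,2s]$, and so that the corresponding $\e$ satisfies $C_2(2\e)^{1/2}<m/2$.
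\item Fix $\kappa\le\e$ with $C_1\kappa^{1/2}E(1+2\Lambda)\le m/4$.
\item Fix an interval $I'\subset I$, of the form $(0,t_*]$ or $[t_*,\infty)$, with $C_1\kappa^{-1/2}\F(I')\le m/4$.
\end{itemize}
Suppose that $H_\kappa(t')\ge m$ and $[e^{-2\Lambda}t',t']\subset I'$. By \eqref{mono est}, $H_\kappa\ge m/2$ on $[e^{-2\Lambda}t',t']$. Choose a good time $s$ with $[s,2s]\subset[e^{-2\Lambda}t',e^{-\Lambda}t']$. Then \eqref{gap2} excludes $J=0$, and \eqref{gap1} gives $H_\kappa(s)\ge m$. We can therefore repeat the argument with $s$ in place of $t'$.

Starting from the times $t_n$, we conclude in both cases that $H_\kappa(t)\ge m/2$ for all $t$ sufficiently close to $\ast$. A final application of \eqref{gap2} shows that $J(t)\ge1$ for all $t\in\G$ sufficiently close to $\ast$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{rates}]
If ($a$) fails, then $\e(t_n)t_n/\lambda_n\to0$ along a subsequence. Consider the rescaled maps on a fixed ball. By \eqref{out}, their energy tends to zero outside a set whose measure tends to zero. Their gradients thus tend to zero in $L^1_{\mathrm{loc}}$, and the limit is constant, a contradiction. Part ($b$) follows from \eqref{in} and H\"older's inequality.
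\end{proof}

\begin{proof}[Proof of Theorem~\ref{loc}]
After a translation in time, $\phi$ is defined for $t\ge t_0$ and is constant for $|x|\ge t-1$. The identity in the proof of Lemma~\ref{mono} then holds with $\kappa=0$ and no boundary term, so that $\D([t_0,\infty))\lesssim H_0(t_0)<\infty$. For each $\eta\le\eta_0$, all sufficiently large times are therefore $\eta$-good, and $A(t)\to0$ by \eqref{A good}. By \eqref{bad}, the times that are not $\eta$-good have logarithmic measure $O(\eta^{-2})$, with a constant depending on $\phi$. Together with \eqref{A good} this gives $A\in L^p(dt/t)$ for $p>4E/c_1$.
\end{proof}

\section{Approximation by an almost harmonic map}\label{approx}

From now on $\phi$ satisfies the hypotheses of Proposition~\ref{local}. We introduce a length scale $h$ with
\begin{equation}\label{h}
\eta^b\le h\le h_0 .
\end{equation}
Here $h_0=h_0(E,M)$ is small, and $b\in(0,\frac13)$ is a small numerical constant.

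In the expression $h^{-C}$, the exponent is always numerical. We call a quantity \emph{negligible} if it is $O(\eta^{\alpha}h^{-C})$ for numerical constants $\alpha,C>0$ that do not depend on $b$. Only finitely many such quantities occur. We may therefore fix $b$ and $h_0$ so that each of them is at most $h^{10}$.

\subsection{The energy on hyperboloids}
Let $I_h=\{|\tau|\le\log(1/h)+3\}$. By \eqref{geom}, the set $I_h\times\{d\ge h/2\}$ lies in $K([\eta,\eta^{-1}])$.

\begin{lem}\label{basic}
\begin{itemize}
\item[($a$)] The integral of $\Omega^2|\phi_\tau|^2$ over $I_h\times\{d\ge h/2\}$ is negligible.
\item[($b$)] For every unit interval $I'\subset I_h$ and every $\ell\in[h/2,1]$,
\[
\int_{I'}\int_{\ell\le d\le2\ell}e\,dz\,d\tau\le C_0E\ell .
\]
\item[($c$)] Let $\zeta(z)$ be supported in $\{d\ge h/2\}$, with $|\zeta|\le1$ and $|\nabla\zeta|\lesssim h^{-1}$. Then $\int\zeta e(\tau)\,dz-\int\zeta e(\tau')\,dz$ is negligible, uniformly in $\tau,\tau'\in I_h$.
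\end{itemize}
\end{lem}

\begin{proof}
We have $\Omega^2|\phi_\tau|^2d\tau\,dz=|S\phi|^2\rho^{-3}dx\,dt$ and $t/\rho\le2/h$, which gives ($a$).

In ($b$), by \eqref{geom}, the region of integration satisfies $t\simeq s$, $\rho\simeq\ell s$, $u\simeq\ell^2s$, and $\omega\simeq\ell^{-1}$ for some $s>0$, with numerical constants. By \eqref{e lab} and the identity $Y=X_0-\omega^{-1}\uL$, we must integrate
\[
\rho^{-1}|X_0\phi|^2+\frac{\ell}{s}|\p\phi|^2+\frac1{\ell s}|\nabla_\theta\phi|^2
\]
with respect to $dx\,dt$. The first term is negligible by ($a$). The second and third contribute a numerical multiple of $E\ell$, by the energy bound and \eqref{flux} respectively.

Part ($c$) follows by integrating \eqref{cons} against $\zeta$ and using ($a$) and ($b$).
\end{proof}

\subsection{Removal of the bubbles}
Let $\e_1=\e_1(M)>0$ be a small constant, to be fixed in Lemma~\ref{nonlin}. Consider the points $z$ with $d(z)\ge2h$ and
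\begin{equation}\label{conc}
\int_0^1\int_{B(z,h)}e\ge\e_1 .
\end{equation}
Let $Z$ be a maximal set of such points with mutual distances at least $2h$. Summing Lemma~\ref{basic}($b$) over dyadic $\ell$, we find
\begin{equation}\label{Z}
\#Z\le C_0E,\qquad d(z)\ge d_0\quad\text{for }z\in Z,
\end{equation}
where $d_0=d_0(E,M)>0$. Define
\[
O_j:=\{z\in\Di: d(z)>jh,\ \dist(z,Z)>jh\}.
\]
No point of $O_2$ satisfies \eqref{conc}. Sobolev inequalities and interior elliptic estimates will be applied on discs of radius comparable to $h$ and then summed. Each passage from $O_j$ to $O_{j+1}$ thus costs a factor $h^{-C}$.

\begin{lem}\label{nonlin}
If $\e_1$ is small enough, then for all $\xi\in H^1_0((-1,2)\times O_3)$,
\begin{equation}\label{N bound}
\Big|\iint\ang{\NN,\xi}\,d\tau\,dz\Big|\lesssim h^{-C}\|\xi\|_{H^{2/3}} .
\end{equation}
If in addition $\|\xi\|_{H^1}\lesssim h^{-C}$, then
\begin{equation}\label{weak}
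\Big|\iint\ang{\nabla\phi,\nabla\xi}\,d\tau\,dz\Big|\lesssim h^{-C}\|\xi\|_{L^2}^{1/3}+\text{\emph{negligible}}.
\end{equation}
\end{lem}

\begin{proof}
Let $(\tau_0,z_0)\in[-1,2]\times O_2$. By Lemma~\ref{basic}($c$), $\int_{B(z_0,h/2)}e(\tau)\,dz\le2\e_1$ for every $\tau\in I_h$. Since $\Omega\ge2$, this disc contains the hyperbolic ball of radius $h$ about $z_0$.

Apply a dilation and a Lorentz transformation which send $(\tau_0,z_0)$ to $(t,x)=(1,0)$. In the new frame, \eqref{e lab} gives a time $t'$ with $|t'-1|\le h/100$ at which the energy in $B(0,h/4)$ is at most a numerical multiple of $\e_1$. If $\e_1$ is small compared with $\e_0$, a rescaling of Lemma~\ref{box} bounds $\Box\phi$ in $H^{-2/3}$, by $O(h^{-C})$, on the space-time ball of radius $h/20$ about $(1,0)$.

On this ball the change of variables to $(\tau,z)$ and its inverse are $O(h^{-C})$ in $C^2$, and $\NN\,d\tau\,dz=\rho^{-1}\Box\phi\,dx\,dt$. A partition of unity with $O(h^{-C})$ elements now yields \eqref{N bound}.

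By \eqref{hyp},
\[
\iint\ang{\nabla\phi,\nabla\xi}=-\iint\ang{\NN,\xi}+\iint\Omega^2\ang{\phi_\tau,\xi_\tau-\xi}.
\]
Thus \eqref{weak} follows from \eqref{N bound}, the inequality $\|\xi\|_{H^{2/3}}\le\|\xi\|_{L^2}^{1/3}\|\xi\|_{H^1}^{2/3}$, and Lemma~\ref{basic}($a$).
\end{proof}

\subsection{Construction of the almost harmonic map}
Fix $\chi\in C_0^\infty((0,1))$ with $\chi\ge0$ and $\int\chi=1$, and put
\[
V_0(z):=\int\chi(\tau)\phi(\tau,z)\,d\tau .
\]

\begin{lem}\label{V}
There is a smooth map $V:\overline{O_8}\to\R^n$ with $\|\nabla V\|_{L^\infty}\lesssim h^{-C}$, such that
\[
\|\T(V)\|_{L^{15/7}(O_8)}+\|\nabla(\phi-V)\|_{L^2((0,1)\times O_8)}+\|V-V_0\|_{L^\infty(O_8)}
\]
is negligible.
\end{lem}

\begin{proof}
\emph{Step 1: Estimates for $V_0$.} Let $\psi=\phi-V_0$. By Lemma~\ref{basic}, $\psi$ is negligible in $L^2((-1,2)\times\{d>h\})$ and bounded in $H^1$ of this set. Let $\zeta$ be a cut-off function supported in $(-1,2)\times O_3$ and equal to one on $(0,1)\times O_4$, with first derivatives $O(h^{-1})$. Set
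\[
\xi=\zeta^2\psi,\qquad \tilde\xi=\chi(\tau)\int\xi(\tau',z)\,d\tau' .
\]
Then $\iint\ang{\nabla\psi,\nabla\xi}=\iint\langle\nabla\phi,\nabla(\xi-\tilde\xi)\rangle$, which is negligible by \eqref{weak}. Hence
\begin{equation}\label{psi}
\|\nabla\psi\|_{L^2((0,1)\times O_4)}\ \text{ is negligible}.
\end{equation}
Averaging \eqref{hyp} gives
\begin{equation}\label{V0 eq}
\Delta V_0=\int\chi\NN\,d\tau+\Omega^2\int(\chi-\chi')\phi_\tau\,d\tau .
\end{equation}
By \eqref{N bound}, the right side is $O(h^{-C})$ in $H^{-2/3}$ on $O_3$. Interior regularity and the embedding $H^{4/3}\subset W^{1,3}$ give
\begin{equation}\label{L3}
\|\nabla V_0\|_{L^3(O_4)}\lesssim h^{-C}.
\end{equation}
We will use several times the pointwise inequality
\begin{multline}\label{Gamma}
|\Gamma(W)(\nabla W,\nabla W)-\Gamma(W')(\nabla W',\nabla W')|\\
\lesssim|\nabla(W-W')|\,(|\nabla W|+|\nabla W'|)+|W-W'|\,|\nabla W'|^2 .
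\end{multline}
Since $\psi$ is bounded, it is negligible in $L^3$ as well as in $L^2$. We apply \eqref{Gamma} to $\phi$ and $V_0$, and use \eqref{psi}--\eqref{L3} and Lemma~\ref{basic}($a$). This shows that $\T(V_0)$ is negligible in $L^1(O_4)$.

\emph{Step 2: Two corrections.} Let $\Delta^{-1}$ denote the Newtonian potential in the plane. The function $R_0:=\Delta^{-1}(1_{O_4}\T(V_0))$ is negligible in $W^{1,3/2}(\Di)$. The map $V_1:=V_0-R_0$ satisfies
\[
\Delta V_1=-\Gamma(V_0)(\nabla V_0,\nabla V_0)\quad\text{in }O_4 ,
\]
and the right side is $O(h^{-C})$ in $L^{3/2}$. Since $W^{2,3/2}\subset W^{1,6}$, we get $\|V_1\|_{W^{1,6}(O_5)}\lesssim h^{-C}$. Thus $R_0=V_0-V_1$ is $O(h^{-C})$ in $W^{1,3}(O_5)$. By interpolation it is negligible in $W^{1,5/2}(O_5)$, and hence in $L^\infty(O_6)$. By \eqref{Gamma}, $\T(V_1)$ is negligible in $L^{5/4}(O_6)$.

Next, $R_1:=\Delta^{-1}(1_{O_6}\T(V_1))$ is negligible in $W^{2,5/4}(\Di)\subset W^{1,10/3}(\Di)\subset L^\infty(\Di)$. The map $V:=V_1-R_1$ satisfies
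\[
\Delta V=-\Gamma(V_1)(\nabla V_1,\nabla V_1)\quad\text{in }O_6 ,
\]
with right side $O(h^{-C})$ in $L^3$. Hence $V$ and $\nabla V$ are $O(h^{-C})$ in $W^{2,3}(O_7)$ and $L^\infty(O_7)$ respectively. As $\frac3{10}+\frac16=\frac7{15}$, \eqref{Gamma} shows that $\T(V)$ is negligible in $L^{15/7}(O_7)$.

The other two estimates follow from \eqref{psi} and the bounds on $R_0$ and $R_1$. Finally, mollifying at a sufficiently small scale makes $V$ smooth on $\overline{O_8}$ and preserves all the estimates.
\end{proof}

Lemmas~\ref{basic}($b$) and~\ref{V} imply that
\begin{equation}\label{V energy}
\int_{O_8}|\nabla V|^2\le C_0E,\qquad \int_{O_8\cap\{\ell\le d\le2\ell\}}|\nabla V|^2\lesssim\ell\quad\text{for }\ell\ge h .
\end{equation}

\section{Rigidity}\label{rigid}

We now prove a quantitative form of Lemaire's theorem for the map $V$. Set $\delta:=h^{1/6}$.

\subsection{Smallness near the boundary}

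\begin{lem}\label{circle}
There is a radius $R$ with $1-R\simeq h^{2/3}$ such that $\int_{|z|=R}|\nabla V|^2\,d\theta\lesssim\delta^2$.
\end{lem}

\begin{proof}
Write $z=e^{-y+i\theta}$, so that $y\simeq d$ near the boundary. By \eqref{Z}, the annulus $10h\le y\le8h^{1/3}$ lies in $O_8$. We denote by $\|\cdot\|$ the norm of $L^2(d\theta)$.

\emph{Step 1: The boundary values.} Let $y_0=20h$. We claim that for some $p\in\R^n$,
\begin{equation}\label{Dir}
\|V(y_0,\cdot)-p\|\lesssim h .
\end{equation}
The cylinder $\{0<\tau<1,\ y=y_0\}$ is the set $\{s_0<\log t<s_0+1,\ r=\gamma_1t\}$ for some $s_0$, where $1-\gamma_1\simeq h^2$. Let $g(s,\theta)=\phi(e^s,e^s,\theta)$ be the restriction of $\phi$ to the light cone. For $t=e^s$, the Cauchy--Schwarz inequality gives
\[
\|\phi(t,\gamma_1t,\cdot)-g(s,\cdot)\|^2\lesssim h^2\int_{\Sigma_t}|\p_r\phi|^2\,dx\lesssim h^2 .
\]
The flux through the light cone equals $\iint(|g_s|^2+|g_\theta|^2)\,ds\,d\theta$ and is at most $\eta$. By Poincar\'e's inequality, $g$ is within $O(\eta^{1/2})$ of a constant $p$ in $L^2((s_0,s_0+1)\times\Sp^1)$. Averaging in $\tau$ gives \eqref{Dir} for $V_0$, and then for $V$ by Lemma~\ref{V}.

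\emph{Step 2: The nonlinear term.} For $y_0\le\ell\le2h^{1/3}$, let $\zeta(y)$ be supported in $[\ell/2,4\ell]$ and equal to one on $[\ell,2\ell]$, with $|\zeta'|\lesssim\ell^{-1}$. By \eqref{V energy}, $\nabla V$ is $O(\ell^{1/2})$ in $L^2$ on the support of $\zeta$. Integration by parts and the embedding $W^{1,1}\subset L^2$ give, respectively,
\begin{align*}
\|\zeta\nabla^2V\|_{L^2}&\lesssim\|\zeta|\nabla V|^2\|_{L^2}+\|\T(V)\|_{L^2}+\ell^{-1/2},\\
\|\zeta|\nabla V|^2\|_{L^2}&\lesssim\ell^{1/2}\|\zeta\nabla^2V\|_{L^2}+1 .
\end{align*}
As $\ell$ is small, it follows that $\|\zeta|\nabla V|^2\|_{L^2}\lesssim1$. Hence $f:=V_{yy}+V_{\theta\theta}$ is $O(1)$ in $L^2$ on each annulus $\ell\le y\le2\ell$. Summing over dyadic $\ell$,
\begin{equation}\label{f}
\int_{y_0}^{2h^{1/3}}\|f(y,\cdot)\|\,dy\lesssim h^{1/6}.
\end{equation}

\emph{Step 3: The tangential derivative.} By \eqref{V energy} we can choose $y_1\in[h^{1/3},2h^{1/3}]$ with $\|V_\theta(y_1,\cdot)\|\lesssim1$. For $k\ne0$, the Fourier coefficients in $\theta$ satisfy $\hat V_k''-k^2\hat V_k=\hat f_k$ on $[y_0,y_1]$. The Dirichlet Green's function of this equation is bounded by $1/(2|k|)$. The two homogeneous solutions that equal $1$ at one endpoint and $0$ at the other are bounded by $e^{-|k|(y-y_0)}$ and $(y-y_0)/(y_1-y_0)$. Therefore
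\[
|k||\hat V_k(y)|\le\frac{|\hat V_k(y_0)|}{y-y_0}+\frac{y-y_0}{y_1-y_0}\,|k||\hat V_k(y_1)|+\int_{y_0}^{y_1}|\hat f_k|\,dy' .
\]
Taking the $\ell^2$ norm over $k\neq0$ and using \eqref{Dir} and \eqref{f}, we obtain
\begin{equation}\label{tan}
\|V_\theta(y,\cdot)\|\lesssim h^{1/3}+h^{1/3}+h^{1/6}\lesssim\delta\qquad\text{for }y\in[h^{2/3},2h^{2/3}].
\end{equation}

\emph{Step 4: The normal derivative.} Let $q(y)$ be smooth and nondecreasing, equal to $0$ for $y\le h^{2/3}$ and to $1$ for $y\ge2h^{2/3}$, with $q'\lesssim h^{-2/3}$. The vector field $\mathbf q:=q\,z\cdot\nabla$ is smooth on $\Di$. Multiply \eqref{hyp} by $\chi(\tau)\,\mathbf q\phi$, which is orthogonal to $\NN$, and integrate over the whole disc, including the neighborhood of $Z$. This gives
\begin{multline*}
\frac12\iiint\chi\,q'\big(|\phi_y|^2-|\phi_\theta|^2\big)\,dy\,d\theta\,d\tau\\
=\iint\Big((\chi-\chi')\,\Omega^2\ang{\phi_\tau,\mathbf q\phi}+\frac12\chi\dv(\Omega^2\mathbf q)\,|\phi_\tau|^2\Big)\,dz\,d\tau .
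\end{multline*}
The right side is negligible by Lemma~\ref{basic}. On the left we may replace $\phi$ by $V$, by Lemma~\ref{V}. In view of \eqref{tan},
\[
\int q'(y)\big(\|V_y\|^2+\|V_\theta\|^2\big)\,dy\lesssim\delta^2 .
\]
Since $\int q'=1$, the lemma follows.
\end{proof}

\subsection{Propagation of smallness}
Let $\sigma:=\p_zV$, regarded as a section of the complexified pull-back of $(T\R^n,\tilde g)$. We write $(\cdot,\cdot)$ and $|\cdot|$ for its Hermitian product and norm, and $D$ for the pull-back connection. Thus $D_{\bar z}\sigma=\frac14\T(V)$, and $|\sigma|$ is comparable to $|\nabla V|$.

\begin{lem}\label{Bochner}
The function $\Phi:=\log(1+|\sigma|^2/\delta^2)$ satisfies $\Delta\Phi\ge\dv\mathbf b-\mu$ in $O_8$, where
\[
|\mathbf b|\le C_0\frac{|\T(V)|}{\delta},\qquad \mu=C_0\Big(|\nabla V|^2+\frac{|\T(V)|^2}{\delta^2}\Big).
\]
\end{lem}

\begin{proof}
Put $w=\delta^2+|\sigma|^2$, $\alpha=(D_z\sigma,\sigma)$, and $\beta=(D_{\bar z}\sigma,\sigma)$. Then $\p_zw=\alpha+\bar\beta$. Commuting $D_z$ and $D_{\bar z}$, we find
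\[
\p_z\p_{\bar z}w=2\operatorname{Re}\p_z\beta+|D_z\sigma|^2-|D_{\bar z}\sigma|^2+\mathcal R,\qquad|\mathcal R|\le C_0|\nabla V|^2|\sigma|^2 ,
\]
where $\mathcal R$ is the curvature term. Now use
\[
\frac{\p_z\beta}w=\p_z\Big(\frac\beta w\Big)+\frac{\beta(\alpha+\bar\beta)}{w^2},\qquad 2\operatorname{Re}\big(\beta(\alpha+\bar\beta)\big)-|\alpha+\bar\beta|^2=|\beta|^2-|\alpha|^2 .
\]
This gives
\[
\p_z\p_{\bar z}\log w=2\operatorname{Re}\p_z\Big(\frac\beta w\Big)+\Big(\frac{|D_z\sigma|^2}w-\frac{|\alpha|^2}{w^2}\Big)+\frac{|\beta|^2}{w^2}-\frac{|D_{\bar z}\sigma|^2}w+\frac{\mathcal R}w .
\]
The second and third terms are nonnegative. To conclude, note that $|\beta|/w\le|D_{\bar z}\sigma|/(2\delta)$ and $w\ge\delta^2$.
\end{proof}

\begin{lem}\label{const}
There are $c_2=c_2(M)>0$ and $p\in\R^n$ such that
\[
\|\phi-p\|_{L^2((-1,2)\times\{d>h\})}\lesssim h^{c_2/E}.
\]
\end{lem}

\begin{proof}
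Let $R$ be as in Lemma~\ref{circle} and let $\U:=O_8\cap\{|z|<R\}$. By \eqref{Z}, $\U$ is the disc of radius $R$ with the closed discs $\overline{B(z_j,8h)}$, $z_j\in Z$, removed. We construct three comparison functions.

First, let $\Phi_1:=\Delta^{-1}\dv(1_\U\mathbf b)$. Since $\|\mathbf b\|_{L^{15/7}(\U)}\le1$ by Lemma~\ref{V}, and $\frac{15}7>2$, the function $\Phi_1$ is continuous and $|\Phi_1|\lesssim1$ on $\Di$.

Second, for a constant $B>0$ define
\[
\nu:=1_\U\,\mu\,dz+2\pi B\sum_{z_j\in Z}\delta_{z_j},\qquad \Phi_2(z):=\frac1{2\pi}\int\log\frac2{|z-z'|}\,d\nu(z')\ge0 .
\]
On the circles $|z-z_j|=8h$ we have $\Phi_2\ge B\log(1/(4h))$. On the other hand $\Phi\le C\log(1/h)$ on $\overline\U$ with a numerical constant $C$, because $|\nabla V|\lesssim h^{-C}$ and $h\le h_0$. We can thus fix a numerical value of $B$ for which $\Phi\le\Phi_2$ on these circles. By \eqref{Z}, \eqref{V energy}, and Lemma~\ref{V},
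\begin{equation}\label{mass}
\nu(\Di)\le C_0E .
\end{equation}

Third, let $P\ge1$ be the harmonic function on $\{|z|<R\}$ with boundary values $1+|\sigma|^2/\delta^2$. Then $\log P$ is nonnegative and superharmonic, and it equals $\Phi$ on $|z|=R$. By Lemma~\ref{circle}, $\int P\,dz\lesssim1$.

By Lemma~\ref{Bochner}, $\Phi-\Phi_1-\Phi_2-\log P$ is subharmonic in $\U$. It is continuous on $\overline\U$ and at most $\|\Phi_1\|_{L^\infty}$ on $\p\U$. The maximum principle gives
\begin{equation}\label{pointwise}
|\nabla V|^2\lesssim\delta^2Pe^{\Phi_2}\qquad\text{in }\U .
\end{equation}
If $\nu\neq0$, Jensen's inequality yields
\[
\int_\Di\exp\Big(\frac{2\pi\Phi_2}{\nu(\Di)}\Big)dz\le\int\!\!\int_\Di\frac2{|z-z'|}\,dz\,\frac{d\nu(z')}{\nu(\Di)}\le8\pi .
\]
By \eqref{mass}, the set where $P>\delta^{-1/2}$ or $e^{\Phi_2}>\delta^{-1/2}$ therefore has measure $O(\delta^{1/2}+\delta^{\pi/(C_0E)})$. Off this set, \eqref{pointwise} gives $|\nabla V|^2\lesssim\delta$. On it we use \eqref{V energy} and the Cauchy--Schwarz inequality. We obtain $\int_\U|\nabla V|\lesssim h^{2c_2/E}$ for some $c_2=c_2(M)\in(0,\frac1{10})$.

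The set $\{d>h\}\setminus\U$ has measure $O(h^{2/3})$. Hence, by Lemmas~\ref{basic}($b$) and~\ref{V},
\[
\int_0^1\int_{d>h}|\nabla\phi|\,dz\,d\tau\lesssim h^{2c_2/E}.
\]
Let $p$ be the mean of $\phi$ over $(0,1)\times\{d>h\}$. Poincar\'e's inequality and Lemma~\ref{basic}($a$) show that $\phi-p$ is $O(h^{2c_2/E})$ in $L^1((-1,2)\times\{d>h\})$. Since $\phi$ is bounded, the lemma follows.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Proposition~\ref{local}]
We apply Lemma~\ref{const} with $h=\eta^b$ and obtain a constant $p$. We then apply the results of Section~\ref{approx} a second time, at the larger scale
\[
h:=\eta^{2c_1/E}=\e^2 ,
\]
where $c_1=c_1(M)>0$ is small. For $\eta\le\eta_0$ this scale satisfies \eqref{h}. From now on $Z=\{z_1,\dots,z_J\}$, $O_j$, and $I_h$ refer to the new scale. Put
\[
v_j:=\frac{2z_j}{1+|z_j|^2}.
\]
By \eqref{Z}, $J\le C_0E$ and $|v_j|\le\gamma:=1-d_0^2/2$.

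\emph{Step 1: Proof of \eqref{out}.} Take $\xi=\zeta^2(\phi-p)$ in \eqref{weak}, with $\zeta$ as in the proof of Lemma~\ref{V}. Together with Lemma~\ref{basic}($a$), this gives
\[
\int_0^1\int_{O_4}e\lesssim h^{-C}\eta^{bc_2/(3E)}+h^{10}\lesssim h^{10},
\]
provided $c_1$ is small in terms of $bc_2$. By Lemma~\ref{basic}($c$), $\int_{O_5}e(\tau)\,dz\lesssim h^{10}$ for every $\tau\in I_h$.

The map $z\mapsto x/t=2z/(1+|z|^2)$ is $2$-Lipschitz. By this and \eqref{geom}, the region
\[
\mathcal W:=\Big\{1\le t\le2,\ \ |x|\le(1-\tfrac\e2)t,\ \ |x-tv_j|\ge\tfrac\e2t\ \text{ for all }j\Big\}
\]
is contained in $I_h\times O_5$. It follows from \eqref{e lab} that
\[
\iint_{\mathcal W}|\p\phi|^2\,dx\,dt\lesssim h^{-2}\,|I_h|\,h^{10}\lesssim h^7 .
\]
Let $\zeta(x/t)$ be supported in the sections of $\mathcal W$ and equal to one on the set in \eqref{out}, with $|\nabla\zeta|\lesssim\e^{-1}$. Local conservation of energy gives
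\[
\sup_{1\le t\le2}\int\zeta(x/t)\,|\p\phi(t)|^2\,dx\lesssim\e^{-1}\iint_{\mathcal W}|\p\phi|^2\,dx\,dt\lesssim h^6 .
\]
This implies \eqref{out} once $\eta_0$ is small.

\emph{Step 2: Proof of \eqref{in}.} By \eqref{conc} and Lemma~\ref{basic}($c$),
\[
\int_{B(z_j,2h)}e(\tau)\,dz\ge\e_1/2\qquad\text{for all }\tau\in I_h .
\]
Fix $t\in[1,2]$, and let $(\tau_j,z_j)$ be the hyperbolic coordinates of the point $(t,tv_j)$. Since $d(z_j)\ge d_0$, the cylinder $[\tau_j,\tau_j+h]\times B(z_j,2h)$ lies within distance $O(h)$ of $(t,tv_j)$, and $\omega\simeq\rho\simeq1$ on it. By \eqref{e lab}, the integral of $|\p\phi|^2$ over this cylinder is $\gtrsim h$.

There is thus a time within $O(h)$ of $t$ at which a ball of radius $O(h)$ about $tv_j$ carries energy at least some $a=a(E,M)>0$. By finite speed of propagation the same is true at time $t$, for a larger ball whose radius is still $O(h)$. As $h=\e^2$, this ball is contained in $B(tv_j,\e t)$, which proves \eqref{in}.
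\end{proof}

\end{document}
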